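\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Prop}[Cor]{Proposition}
\newtheorem{Lem}[Cor]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Cor]{Definition}
\newtheorem{Rem}[Cor]{Remark}

\def\R{{\mathbb R}} \def\C{{\mathbb C}} \def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}} \def\A{{\mathbb A}} \def\M{{\mathbb M}}
\def\bG{\mathbf G} \def\bT{\mathbf T} \def\bZ{\mathbf Z}
\def\bM{\mathbf M} \def\bX{\mathbf X}
\def\fg{{\mathfrak g}} \def\fz{{\mathfrak z}}
\def\fs{{\mathfrak s}} \def\ft{{\mathfrak t}}
\def\Qb{\overline{\Q}}
\DeclareMathOperator{\disc}{disc} \DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad} \DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal} \DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL} \DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title[A Masser--W\"ustholz theorem for Shimura varieties]
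{A Masser--W\"ustholz endomorphism estimate for all Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $s$ be an algebraic point of an arbitrary Shimura variety. We prove that the lattice of Hodge classes in the adjoint Hodge structure at $s$ has discriminant bounded by a polynomial in the degree and the height of $s$. For Siegel varieties this gives the endomorphism and isogeny estimates of Masser and W\"ustholz. For special points it gives the Galois bound of Binyamini, Schmidt and Yafaev. The proof uses neither abelian varieties nor $p$-adic Hodge theory. It rests on point counting in Hecke orbits and on an elementary bound for the variation of heights under Hecke correspondences.
\end{abstract}
\maketitle

\section{Introduction}

Our conventions on Shimura varieties are those of \cite{Milne}. Throughout, $(\bG,\bX)$ is a Shimura datum with $\bG$ of adjoint type, $K\subset\bG(\A_f)$ is a compact open subgroup, and
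$$
S=\bG(\Q)\backslash \bX\times\bG(\A_f)/K .
$$
The datum need not be of abelian type. Put $n=\dim S$ and $N=\dim\bG$. Fix a number field $F$, containing the reflex field, over which the components of $S$ are defined. For $s\in S(\Qb)$ put $d(s)=[F(s):F]$, and let $h(s)\ge1$ be one plus the logarithmic Weil height of $s$ in a projective embedding of the Baily--Borel compactification.

The theorems of Masser and W\"ustholz \cite{MW1,MW2} bound the isogenies and endomorphisms of an abelian variety by a polynomial in its degree and height. They are the usual way to pass from upper bounds for heights to lower bounds for Galois orbits, as in Tsimerman's proof of the Andr\'e--Oort conjecture for $\mathcal A_g$ \cite{Ts2}. Their proofs use the exponential map of the abelian variety, which has no counterpart for a general Shimura variety. Binyamini, Schmidt and Yafaev \cite{BSY} pointed out the lack of an analogue and found a substitute for special points. We prove an endomorphism estimate for all algebraic points.

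Let $\fg$ be the Lie algebra of $\bG$ and $B$ its Killing form. Fix a lattice $\fg_\Z\subset\fg$, closed under the bracket, such that $\fg_{\widehat\Z}=\fg_\Z\otimes\widehat\Z$ is stable under $K$. A point $s=[x,g]$ determines the lattice $\fg_s=\fg\cap\Ad(g)\fg_{\widehat\Z}$, with the Hodge structure $\Ad\circ\,x$ of weight zero.

\begin{Def}
Let $\Lambda(s)\subset\fg_s$ be the lattice of classes of type $(0,0)$. The form $-B$ is integral and positive definite on $\Lambda(s)$. We write $\disc(s)$ for its Gram determinant, which is $1$ if $\Lambda(s)=0$.
\end{Def}

On a Siegel variety, $\Lambda(s)$ consists of the endomorphisms that are skew for the Rosati involution. In general it is a lattice in the Lie algebra of the centraliser of the Mumford--Tate group.

In what follows, implied constants and the letter $C$ denote positive numbers depending only on $S$ and on fixed auxiliary choices. The value of $C$ may change at each occurrence.

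\begin{Thm}\label{thm:main}
For every $s\in S(\Qb)$ we have
$$
\disc(s)\ll\bigl(d(s)\,h(s)\bigr)^{C}.
$$
\end{Thm}

For Shimura varieties of abelian type this can be deduced from \cite{MW2}. The new cases are the remaining ones, which include those of types $E_6$ and $E_7$. Our proof treats all types alike, and recovers the two earlier results.

\begin{Cor}\label{cor:known}
\begin{enumerate}
\item \textup{(Masser--W\"ustholz.)} Let $A$ be a principally polarised abelian variety of dimension $g$ over a number field of degree $d$, with Faltings height at most $h\ge1$. Then $\End(A_{\Qb})$ is generated by elements $f$ with $\tr(ff^\dagger)\ll_g(dh)^{C(g)}$. Two such varieties that are isogenous over $\Qb$ are linked by an isogeny of degree $\ll_g(dh)^{C(g)}$.
\item \textup{(Binyamini--Schmidt--Yafaev.)} If $s$ is special, its discriminant in the sense of \cite{BSY} is $\ll(d(s)h(s))^C$.
\end{enumerate}
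\end{Cor}

In \cite{BSY}, the Andr\'e--Oort conjecture was reduced to a height bound, later proved by Pila, Shankar and Tsimerman \cite{PST}. Theorem~\ref{thm:main} gives a similar reduction for part of the Zilber--Pink conjecture. For $\Xi\subset\fg$, let $\bX_\Xi\subset\bX$ be the locus where all elements of $\Xi$ are Hodge classes. The image in $S$ of a component of $\bX_\Xi\times\{g\}$ is a special subvariety, which we call \emph{of endomorphism type}.

\begin{Thm}\label{thm:ZP}
Let $\mathcal C\subset S$ be an irreducible curve over $\Qb$ that lies in no weakly special subvariety of positive codimension, and let $A>0$. Only finitely many $s\in\mathcal C(\Qb)$ with $h(s)\le A\,d(s)^A$ lie on a special subvariety of endomorphism type of codimension at least two.
\end{Thm}

Height bounds of this shape are what the $G$-function method produces; see for instance \cite{Papas}, where such a bound is combined with the isogeny estimate.

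We deduce Theorem~\ref{thm:main} from two statements about Hecke orbits. For $a\in\bG(\A_f)$, let $\|a\|$ be the least positive integer $m$ such that $m\Ad(a)$ and $m\Ad(a)^{-1}$ map $\fg_{\widehat\Z}$ into itself. This function is submultiplicative and invariant under $K$ on both sides. We call $[x,ga]$ a \emph{Hecke translate} of $[x,g]$ \emph{of size at most $\Delta$} if $\|a\|\le\Delta$.

\begin{Thm}\label{thm:count}
Let $s\in S(\C)$ and $D,H\ge1$. The number of algebraic Hecke translates $s'$ of $s$ of size at most $e^H$ with $d(s')\le D$ and $h(s')\le H$ is $\ll(DH)^C$.
\end{Thm}

\begin{Thm}\label{thm:height}
If $s'$ is a Hecke translate of $s\in S(\Qb)$ of size at most $\Delta$, then $h(s')\ll h(s)+\log\Delta$.
\end{Thm}

The plan of producing many points of the same degree and then counting them is due to Schmidt \cite{Schmidt} and is the plan of \cite{BSY}. There the points form the orbit of a torus, and they are algebraic in $\bX$ as well as in $S$. Here they form the orbit of the centraliser of the Mumford--Tate group, which plays the role of Zarhin's trick. They are usually transcendental in $\bX$, so we count the rational group elements that relate them, using Binyamini's theorem \cite{Bi}.

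For abelian varieties, Theorem~\ref{thm:height} is a weak form of Faltings' isogeny inequality \cite{Fa}. One expects the general case to follow also from the canonical heights of \cite{PST}. We prove it directly, by bounding wild ramification. Other recent work in the abelian case includes an extension of \cite{MW2} to Hodge tensors \cite{Likely} and a new proof of Faltings' isogeny theorem \cite{XY}.

\begin{Rem}
Theorem~\ref{thm:main} falls short of a full isogeny estimate outside the abelian type. An isogeny $A\to A'$ gives an adjoint Hodge class on a larger Siegel variety, and no such enlargement is available for two Hodge generic points of type $E_7$. We do not bound the size of a Hecke operator relating two such points, nor Hodge classes in arbitrary tensor spaces. The implied constant is ineffective, since we use the Brauer--Siegel theorem. The height bound in Theorem~\ref{thm:ZP} is a hypothesis. A preprint on the effective Zilber--Pink conjecture, which we have not seen, is cited in \cite{ADEF} and may supersede Theorem~\ref{thm:ZP}.
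\end{Rem}

\section{Proof of Theorem~\ref{thm:main}}

Here we assume Theorems~\ref{thm:count} and~\ref{thm:height}; they are proved in Sections~\ref{sec:count} and~\ref{sec:height}.

Passing to a subgroup of finite index in $K$ changes degrees and heights by bounded factors, and changes neither $\Lambda(s)$ nor sizes. So for the rest of the paper we assume that $K=\prod_pK_p$ and that $K_3$ acts trivially on $\fg_\Z/3\fg_\Z$. The eigenvalues of an element of $K_3$ then generate a torsion-free group. Hence $K$ is neat, and
\begin{equation}\label{eq:neat}
\text{each element of $K_3$ generates a group with connected Zariski closure.}
\end{equation}

Fix $s=[x,g]\in S(\Qb)$, and write $d,h,\Lambda$ for $d(s),h(s),\Lambda(s)$. Let $\bM$ be the Mumford--Tate group of $x$, let $\bZ^+$ be its centraliser in $\bG$, and let $\bZ$ be the identity component of $\bZ^+$. Then $\bZ^+(\Q)$ is the stabiliser of $x$ in $\bG(\Q)$, the group $\bZ^+(\R)$ is compact, and $\bZ$ is reductive with Lie algebra $\fz=\Lambda\otimes\Q$. Put
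$$
K_s=gKg^{-1},\qquad \|z\|_s=\|g^{-1}zg\|,\qquad s_z=[x,zg].
$$
Thus $\|z\|_s$ is the common denominator of $\Ad(z)^{\pm1}$ on $\fg_s$, and $s_z$ is a Hecke translate of $s$ of size at most $\|z\|_s$.

The determinant of $B$ on $\fg_s$ does not depend on $s$. For the Hodge metric on $\fg_\R$, the group $\bZ^+(\R)$ acts by isometries, and $|\xi|:=(-B(\xi,\xi))^{1/2}$ is the Hilbert--Schmidt norm of $\ad\xi$ for $\xi\in\fz$. Let $\fz(t)$ be the $\Q$-span of the $\xi\in\Lambda$ with $|\xi|\le t$. Put
$$
\Theta=d\,h\log(3\disc(s)).
$$
We will show that $\fz=\fz(C\Theta^C)$.

\begin{Prop}\label{prop:few}
For $\Delta\ge2$, the number of points $s_z$ with $z\in\bZ(\A_f)$ and $\|z\|_s\le\Delta$ is $\ll(dh\log\Delta)^C$.
\end{Prop}

\begin{proof}
By Theorems~\ref{thm:count} and~\ref{thm:height}, it is enough to show that $d(s_z)\ll d$.

Since $\bG$ is adjoint, the Shimura variety of infinite level has complex points $\bG(\Q)\backslash\bX\times\bG(\A_f)$. The right action of $\bG(\A_f)$ on it is defined over $F$. The stabiliser of $\tilde s=[x,g]$ is $g^{-1}\bZ^+(\Q)g$, which meets $K$ trivially by neatness. For $\sigma\in\operatorname{Aut}(\C/F(s))$ we can therefore write $\sigma\tilde s=\tilde sk_\sigma$ with a unique $k_\sigma\in K$, and $\sigma\mapsto k_\sigma$ is a homomorphism. The points $\tilde s$ and $\sigma\tilde s$ have the same stabiliser, so $\kappa_\sigma=gk_\sigma g^{-1}$ normalises $\bZ^+(\Q)$.

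The $\Q$-span of $\Ad\bZ^+(\Q)$ commutes with $\bM$. It contains $\ad\fz$, because $\bZ(\Q)$ is Zariski dense in $\bZ$. Its intersection with $\ad(\fg\otimes\A_f)$ is thus $\ad\fz$. It follows that $\Ad\kappa_\sigma$ preserves $\fz$, and so acts on $\Lambda$ by an isometry. The isometry group of $\Lambda$ has bounded order. For $\sigma$ in a subgroup of bounded index, $\kappa_\sigma$ therefore centralises $\bZ(\A_f)$, and
$$
\sigma[x,zg]=\tilde s\,k_\sigma g^{-1}zg=[x,\kappa_\sigma zg]=[x,zgk_\sigma].
$$
These $\sigma$ fix every $s_z$.
\end{proof}

\begin{Lem}\label{lem:coincide}
Let $\bZ_1$ be a connected normal $\Q$-subgroup of $\bZ$, and let $z,z'\in\bZ_1(\A_f)$ satisfy $s_z=s_{z'}$. Then $\gamma z=z'\kappa$ for some $\gamma\in\bZ_1(\Q)$ and $\kappa\in K_s\cap\bZ_1(\A_f)$. In particular $\|\gamma\|_s\le\|z\|_s\|z'\|_s$.
\end{Lem}

\begin{proof}
There is such an equation with $\gamma\in\bZ^+(\Q)$ and $\kappa\in K_s$. The component $\kappa_3$ lies in $\bZ^+(\Q_3)$, hence in $\bZ(\Q_3)$ by \eqref{eq:neat}. So $\gamma\in\bZ(\Q)$ and $\kappa\in\bZ(\A_f)$. They have the same image in $\bZ/\bZ_1$. This image is a rational point of a compact subgroup of $(\bZ/\bZ_1)(\A)$, so it has finite order. By \eqref{eq:neat} it is trivial.
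\end{proof}

\subsection{The semisimple part}

Suppose that $\fs=[\fz,\fz]$ is nonzero. By Minkowski's second theorem, $\fz$ is spanned by vectors of $\Lambda$ of length $\ll\disc(s)^{1/2}$. Taking brackets shows that $\Lambda\cap\fs$ has discriminant $\ll\disc(s)^C$. Given a large constant $c_0$, we can thus choose a prime $p$ not dividing this discriminant with
$$
c_0<p\ll\log(3\disc(s)).
$$

On each simple factor of $\fs_\C$, the form $B$ is a rational multiple of the Killing form of $\fs$, and the multiple lies in a finite set depending only on $N$. For large $c_0$, the Lie algebra $\fs_p=(\Lambda\cap\fs)\otimes\Z_p$ therefore has perfect Killing form. By \cite{Vasiu} it is the Lie algebra of an adjoint group scheme over $\Z_p$. That group scheme has a pair of opposite Borel subgroups, by the theorems of Lang and Hensel. Let $e_1,\dots,e_m$ be the union of bases of the Lie algebras of their unipotent radicals. The $e_i$ act nilpotently on $\fg_{\Q_p}$, and they generate $\fs_p$ if $c_0$ is large.

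The next lemma uses an expansion argument modelled on the drift inequalities of Eskin and Margulis \cite{EM}.

\begin{Lem}\label{lem:growth}
Let $\fz'\subset\fz$ be a subspace with $[\fs,\fz']\not\subset\fz'$. If every $\gamma\in\bZ(\Q)$ with $\|\gamma\|_s\le R$ preserves $\fz'$, then $R\ll\Theta^C$.
\end{Lem}

\begin{proof}
Let $\bZ$ act on $\End(\fz)$ by conjugation, and let $\Omega$ be the Casimir operator of $\fs$ on this space. It commutes with $\bZ$ and is diagonalisable. Its eigenvalues lie in a finite subset of $\Q$ depending only on $N$, and its kernel is the space of $\fs$-invariants. Let $W$ be its image. Give $W_{\Q_p}$ the norm $|\cdot|_p$ defined by the lattice $\End(\Lambda\otimes\Z_p)$.

For large $c_0$, the operator $\Omega$ is an isometry of $W_{\Q_p}$. It is a sum of products of two elements of $\fs_p$, and the $e_i$ generate $\fs_p$. Hence
\begin{equation}\label{eq:move}
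\max_i|e_iw|_p=|w|_p\qquad(w\in W_{\Q_p}).
\end{equation}
For $a\in\{0,\dots,p-1\}^m$ put
$$
u_a=\exp(a_1e_1/p)\cdots\exp(a_me_m/p)\in\bZ(\Q_p),\qquad\text{so that}\quad\|u_a\|_s\le p^{N^2}.
$$
Fix $w\ne0$ and a sign. The vector $u_a^{\pm1}w$ is a polynomial in $a$ of degree at most $2N^2$, with linear coefficients $\pm e_iw/p$. By \eqref{eq:move} its Gauss norm is at least $p|w|_p$. Rescaling and counting zeros modulo $p$ gives
\begin{equation}\label{eq:drift}
|u_a^{\pm1}w|_p>|w|_p\quad\text{for all but a proportion $2N^2/p$ of the $a$.}
\end{equation}

Let $\nu\in W$ be the image under $\Omega$ of the orthogonal projector onto $\fz'$. By hypothesis $\nu\ne0$. Let $\Gamma$ be the group of $\gamma\in\bZ(\Q)$ that fix $\nu$ and lie in $K_{s,\ell}$ for all $\ell\ne p$. It is discrete in $\bZ(\Q_p)$ and, by neatness, meets $J=K_{s,p}\cap\bZ(\Q_p)$ trivially. Give $\Gamma\backslash\bZ(\Q_p)$ the right-invariant measure $\mu$ for which the image $E_0$ of $J$ has measure $1$. The function $f(z)=|z^{-1}\nu|_p$ is well defined on this quotient.

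For a compact open set $E$ put $E^+=\bigcup_aEu_a$, which contains $E$. Consider the pairs $(z,a)$ with $z\in E$. Either $f(zu_a)\le f(z)$, or the point $z'=zu_a\in E^+$ satisfies $f(z'u_a^{-1})\le f(z')$. Applying \eqref{eq:drift} to each alternative gives
$$
\mu(E)\le\frac{2N^2}{p}\bigl(\mu(E)+\mu(E^+)\bigr).
$$
For large $c_0$ this implies $\mu(E^+)\ge p^{1/2}\mu(E)$. Iterate $k$ times, starting from $E_0$. We find that the $z\in\bZ(\Q_p)$ with $\|z\|_s\le p^{kN^2}$ meet at least $p^{k/2}$ double cosets $\Gamma zJ$.

We may assume $R\ge1$. Take $k\ge0$ maximal with $p^{2kN^2}\le R$. If two such elements $z,z'$ give the same point of $S$, the element $\gamma$ of Lemma~\ref{lem:coincide} has $\|\gamma\|_s\le R$. It then preserves $\fz'$, so it lies in $\Gamma$. Distinct double cosets therefore give distinct points. Proposition~\ref{prop:few} yields $p^k\ll(dh)^C$, and hence $R<p^{2(k+1)N^2}\ll\Theta^C$.
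\end{proof}

\begin{Lem}\label{lem:short}
Every $\Q$-simple ideal $\fs_1$ of $\fs$ has nonzero intersection with $\fz(C\Theta^C)$.
\end{Lem}

\begin{proof}
Let $\bZ_1\subset\bZ$ be the corresponding normal subgroup. Projecting a suitable $e_i$ and rescaling, we get a nilpotent $e\in\fs_1\otimes\Q_p$ that is primitive in $\fg_s\otimes\Z_p$. Since $B$ is nondegenerate modulo $p$, the operator $\ad e$ is nonzero modulo $p$. Taking logarithms, we see that the elements $\exp(ae/p^k)$ with $0\le a<p^k$ are distinct modulo $K_{s,p}$. Their sizes are at most $p^{kN}$.

By Proposition~\ref{prop:few}, for some $p^k\ll p\,(dh)^C$ two of them give the same point. Lemma~\ref{lem:coincide} provides $\gamma\in\bZ_1(\Q)\cap K_{s,3}$ with $\gamma\ne1$ and $\|\gamma\|_s\ll\Theta^C$. By \eqref{eq:neat}, the Zariski closure of $\langle\gamma\rangle$ has a nonzero Lie algebra $\mathfrak h\subset\fs_1$. Moreover $\ad\mathfrak h$ lies in the span of the $\Ad\gamma^j$ with $0\le j<N$.

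Define $\varpi\colon\End(\fg)\to\fg$ by $B(\varpi(u),\xi)=\tr(u\ad\xi)$. This map is $\bG$-equivariant, and $\varpi(\ad\xi)=\xi$. The vectors $\xi_j=\varpi(\Ad\gamma^j)$ therefore lie in $\fz$, and their span contains $\mathfrak h$. They have denominators $\ll\|\gamma\|_s^N$ relative to $\fg_s$. Since $\Ad\gamma^j$ is orthogonal, the Cauchy--Schwarz inequality gives $|\xi_j|\le\sqrt N$. Hence $\mathfrak h\subset\fz(C\Theta^C)$.
\end{proof}

\begin{Prop}\label{prop:ss}
We have $\fs\subset\fz(C\Theta^C)$.
\end{Prop}

\begin{proof}
Choose $R\ll\Theta^C$ exceeding the bounds in the last two lemmas. For some $1\le j\le N+1$ the spaces $\fz(R^j)$ and $\fz(R^{j+1})$ are equal; call this space $\fz'$. If $\gamma\in\bZ(\Q)$ and $\|\gamma\|_s\le R$, then $\|\gamma\|_s\Ad\gamma$ maps $\Lambda$ into itself and multiplies lengths by at most $R$. So $\gamma$ preserves $\fz'$. By Lemma~\ref{lem:growth}, $[\fs,\fz']\subset\fz'$. By Lemma~\ref{lem:short}, $\fz'$ meets every simple ideal of $\fs$, and therefore contains it.
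\end{proof}

\subsection{The centre}

Let $\bT$ be the connected centre of $\bZ$ and $\ft$ its Lie algebra. Let $L$ be the splitting field of $\bT$ and $d_L$ its absolute discriminant. Let $K^m_\bT$ be the maximal compact subgroup of $\bT(\A_f)$, and put
$$
K_\bT=K_s\cap\bT(\A_f),\qquad I=[K^m_\bT:K_\bT]=\prod_pI_p .
$$
From now on $p$ is again an arbitrary prime.

Let $\mathcal A$ be the $\Q$-span of $\Ad\bT(\Q)$ and $O_{\mathcal A}$ its maximal order. Over $\Qb$, the algebra $\mathcal A$ consists of the operators that are scalar on each weight space of $\bT$. The group $\bG\cap\mathcal A^\times$ centralises $\bM$ and $\bZ$, so its identity component is $\bT$. Inside a maximal torus of $\bG_{\Qb}$, the torus $\bT$ is thus determined by which weights of $\fg$ agree on it. There are therefore only finitely many possibilities for the cocharacter lattice $X_*$ together with the weights of $\bT$. The weights generate the character group, so $[L:\Q]$ is bounded.

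The following comparison is close to one made for Mumford--Tate tori by Daw and Orr \cite{DO}.

\begin{Lem}\label{lem:index}
We have $\ft\subset\fz(CI^5d_L^3)$. There is also a positive integer $m\ll(Id_L)^C$ with $mO_{\mathcal A}\subset\End(\fg_s)$.
\end{Lem}

\begin{proof}
By Minkowski's theorem, $L$ has a basis of algebraic integers $b$ whose conjugates are all $\ll d_L^{1/2}$. Let $\lambda$ run over a bounded basis of $X_*$. The traces of the elements $\lambda\otimes b$ span $\ft=(X_*\otimes L)^{\Gal(L/\Q)}$. Each such trace $\xi$ satisfies $\ad\xi\in O_{\mathcal A}$ and $|\xi|\ll d_L^{1/2}$. We bound the denominator of $\ad\xi$ on $\fg_s$.

For any $p$ we have $\exp(p^2\xi)\in K^m_{\bT,p}$, so $w=\Ad\exp(I_pp^2\xi)$ preserves $\fg_s\otimes\Z_p$. Its eigenvalues are congruent to $1$ modulo $p^2$, so $(w-1)^N$ is divisible by $p^2$. Since $v_p(k)<\log_pN+\lfloor k/N\rfloor$ for all $k\ge1$, the series for $\log w$ shows that $N!\,I_pp^2\ad\xi$ is integral at $p$.

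Now let $p$ be large and unramified in $L$, with $I_p<\sqrt p$. Put $r=\dim\bT$. The group $K^m_{\bT,p}$ surjects onto $\bT(\mathbb F_p)$, which has at least $(p-1)^r$ elements. Two distinct weights agree at only $O(p^{r-1})$ of them. Hence $K_{\bT,p}$ contains an element $t$ at which distinct weights take distinct values modulo $p$. Then $\Z_p[\Ad t]=O_{\mathcal A}\otimes\Z_p$, so $\ad\xi$ is integral at $p$.

The product of the remaining primes is $\ll d_LI^2$. The denominator of $\ad\xi$ is therefore $\ll I^5d_L^2$, and so is that of $\xi$, because $B$ has fixed determinant on $\fg_s$. This proves the first claim.

A bounded integer combination of the vectors just found gives $\xi\in\Lambda\cap\ft$ at which distinct weights take distinct values. Then $\mathcal A=\Q[\ad\xi]$ and $\Z[\ad\xi]\subset\End(\fg_s)$. Take for $m$ the absolute value of the discriminant of the minimal polynomial of $\ad\xi$.
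\end{proof}

\begin{Prop}\label{prop:centre}
We have $Id_L\ll(dh)^C$.
\end{Prop}

\begin{proof}
Since $\bT(\R)$ is compact, the Brauer--Siegel theorem for tori (\cite[Theorem~2.3]{UY}, \cite{Ts1}) gives
$$
\#\bigl(\bT(\Q)\backslash\bT(\A_f)/K^m_\bT\bigr)\gg d_L^{\alpha},
$$
with $\alpha>0$ depending only on $N$. The classes of norms from $\bT(\A_{L,f})$ form a subgroup of bounded index. Indeed, $\bT(\A)/\bT(\Q)\mathrm N_{L/\Q}\bT(\A_L)$ embeds in
$$
\widehat H^0\bigl(\Gal(L/\Q),X_*\otimes\A_L^\times/L^\times\bigr)\simeq\widehat H^{-2}\bigl(\Gal(L/\Q),X_*\bigr)
$$
by the Tate--Nakayama theorem, and the last group has bounded order.

Every ideal class of $L$ contains an integral ideal of norm at most $d_L^{1/2}$. Each norm class therefore has a representative $t$ such that $\Ad(t)^{\pm1}$ have denominator at most $d_L^C$ relative to $O_{\mathcal A}$. By Lemma~\ref{lem:index}, all elements of $tK^m_\bT$ have size $\ll(Id_L)^C$.

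The finite group $K^m_\bT\cap\bT(\Q)$ has bounded order. So these elements represent $\gg Id_L^\alpha$ classes in $\bT(\Q)\backslash\bT(\A_f)/K_\bT$. By Lemma~\ref{lem:coincide}, distinct classes give distinct points of $S$. Proposition~\ref{prop:few} now gives $Id_L^\alpha\ll(dh\log(2Id_L))^C$, and the claim follows.
\end{proof}

Since $\fz=\fs\oplus\ft$, Proposition~\ref{prop:ss}, Lemma~\ref{lem:index} and Proposition~\ref{prop:centre} show that $\fz=\fz(C\Theta^C)$. By Hadamard's inequality,
$$
\disc(s)\ll\bigl(dh\log(3\disc(s))\bigr)^C .
$$
Absorbing the logarithm proves Theorem~\ref{thm:main}.

\section{Point counting with foliations}

We state the form of Binyamini's theorem that we use. Our sets contain algebraic curves, so we need more than the corollary applied in \cite{BSY}.

Let $\M$ be an irreducible affine variety, embedded in an affine space. Let $V\subset\M$ be a closed subvariety and $\Phi\colon\M\to\A^\ell$ a morphism. Let $\boldsymbol\xi=(\xi_1,\dots,\xi_q)$ be regular vector fields on $\M$ that commute and are independent at every point. All these data are defined over a fixed number field. Let $\delta$ bound the degrees and logarithmic heights of the $\xi_i$.

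For $P\in\M(\C)$, the flows of the $\xi_i$ parametrise the germ $\mathcal L_P$ of the leaf through $P$ by a map $\phi_P\colon(\C^q,0)\to\M(\C)$. We assume that $\Phi$ is an immersion on each leaf.

\begin{Thm}[Binyamini]\label{thm:Bi}
Suppose that $\phi_P$ extends to the unit ball of $\C^q$, with values of norm at most $R\ge2$. Let $\mathcal B$ be the image of the ball of radius $1/2$. Then the points of $\Phi(\mathcal B\cap V)$ of degree at most $D$ and logarithmic height at most $H$ lie in a union of $\Q$-irreducible varieties $W_\alpha\subset\A^\ell$ with the following properties.
\begin{enumerate}
\item Their number and degrees are bounded by a polynomial in $\delta$, $D$, $H$ and $\log R$ that depends only on $\M$, $V$ and $\Phi$.
\item For each $\alpha$ there is $P'\in\M(\C)$ such that $\Phi(\mathcal L_{P'}\cap V)$ contains an analytic component of the germ of $W_\alpha$ at $\Phi(P')$.
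\end{enumerate}
\end{Thm}

This is \cite[Theorem~3]{Bi} with a fixed value of the parameter $\varepsilon$. That theorem also places $P'$ near the given ball, which we do not need.

\section{Counting Hecke translates: proof of Theorem~\ref{thm:count}}\label{sec:count}

We may treat one component of $S$ at a time, and enlarge $F$ by a fixed finite extension. The points of the component are $[y,g_0]$, where $g_0$ is fixed and $y$ runs over a component $X$ of $\bX$. Fix $y_0\in X$ and an invariant metric on $X$. The first step of the Hodge filtration, $y\mapsto\mathrm{Fil}^1_y\fg_\C$, embeds $X$ and its compact dual $\check X$ in the Grassmannian of $n$-planes in $\fg_\C$.

The flat bundle on $S$ attached to $\fg$ has regular singularities, and it is defined over $F$ together with its Hodge filtration \cite[Chapter~III]{Milne2}. As in \cite{BSY}, we cover the component by affine open sets, compactify each with a normal crossings boundary, and use compactness. This gives finitely many charts, each consisting of:
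\begin{itemize}
\item an affine open set $U$ over $F$ with \'etale coordinates $x_1,\dots,x_n$;
\item a frame of the bundle on $U$ whose first $n$ vectors span $\mathrm{Fil}^1$;
\item an open subset of $U(\C)$, identified by the coordinates with
$$
\Pi(2\rho)=\{0<|x_i|<2\rho\ \ (i\le k),\quad|x_i-c_i|<2\rho\ \ (i>k)\},
$$
on which the regular functions of $U$ are meromorphic along $x_1\cdots x_k=0$.
\end{itemize}
The smaller sets $\Pi(\rho)$ cover the component.

In each chart, fix a lift to $X$ of the universal cover of $\Pi(2\rho)$. Let $Y$ be the matrix that expresses the frame in a fixed basis of $\fg$. It satisfies $\partial Y/\partial x_i=YA_i$ with $A_i$ regular on $U$. If $E\subset\C^N$ is the span of the first $n$ basis vectors, the lift is given by $\mathrm{Fil}^1_y=YE$. Let $\mathcal F\subset X$ be the union, over all charts, of the lifts of the sectors $|\arg x_i|\le2\pi$ $(i\le k)$ of $\Pi(3\rho/2)$.

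\begin{Lem}\label{lem:cover}
The points of the component with degree at most $D$ and height at most $H$ are covered by $O((DH)^n)$ polydiscs $Q$, each lying in a chart, with the following properties. The radii of $Q$ are $r_i/4n$, where $r_i$ is a power of $2$ with $|\log r_i|\ll DH$. The concentric polydisc $Q'$ of radii $r_i$ has a lift to $\mathcal F$ within distance $O(\log2DH)$ of $y_0$. On this lift, the affine coordinates of $U$ and the entries of $Y^{\pm1}$ are at most $e^{O(DH)}$.
\end{Lem}

\begin{proof}
At such a point of $\Pi(\rho)$, Liouville's inequality gives $|x_i|\ge\epsilon=e^{-O(DH)}$ for $i\le k$. Cut the annulus $\epsilon\le|x_i|\le\rho$ into $O(DH)$ dyadic annuli. Cover each by $O(1)$ discs of radius $r_i/4n$, where $r_i$ is between a quarter and a half of the modulus of the centre. For $i>k$ use $O(1)$ discs of fixed radius. The products of these discs are the $Q$.

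The lift to $X$ is Lipschitz for the hyperbolic metric of $\Pi(2\rho)$, by the Schwarz lemma. The distance to $y_0$ is thus $O(1+\log\log\epsilon^{-1})$. The last assertion holds because meromorphic functions, and solutions of regular singular systems on sectors, have moderate growth.
\end{proof}

It now suffices to count the translates in a single $Q$. Suppose there is one, say $s_1=[y_1,g_0]$. Let $s'=[y,g_0]$ be any other, with $y_1$ and $y$ in the chosen lift. Then $s'$ is a Hecke translate of $s_1$ of size at most $e^{2H}$. Hence $y=\gamma y_1$ for some $\gamma\in\bG(\Q)$ with $\|\gamma\|\ll e^{2H}$. This element moves $y_0$ by $O(\log2DH)$, so the entries of $\Ad\gamma$ are $\ll(DH)^C$. Therefore
\begin{equation}\label{eq:tag}
(s',\Ad\gamma)\ \text{ has degree $\ll D$ and logarithmic height $\ll DH$.}
\end{equation}

Let $\M=U\times\GL_N\times\GL_N\times\mathrm{Mat}_N$, with coordinates $(u,Y,Y_1,\beta)$. Put
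$$
V=\{\det\beta=1,\ \ \beta Y_1E=YE\},\qquad\Phi(u,Y,Y_1,\beta)=(u,\beta).
$$
These data depend only on the chart. Let $r\ll(DH)^C$ be a power of $2$ that exceeds eight times the Euclidean norm of every $\Ad\gamma$ above. We foliate $\M$ by the vector fields
$$
r_i\Bigl(\frac{\partial}{\partial x_i}+\sum_{j,l}(YA_i)_{jl}\frac{\partial}{\partial Y_{jl}}\Bigr),\qquad r\frac{\partial}{\partial\beta_{jl}} .
$$
They commute because the connection is flat. They have $\delta\ll DH$, and $\Phi$ is an immersion on the leaves.

\begin{Lem}\label{lem:alg}
Let $W$ be an irreducible complex algebraic variety, one of whose analytic branches lies in $\Phi(\mathcal L_P\cap V)$ for some $P$. Then $u$ is constant on $W$.
\end{Lem}

\begin{proof}
We have $W\subset U\times\mathrm{SL}_N$. Suppose $u$ is not constant. Then there is a smooth connected algebraic curve mapping to $W$, on which $u$ is not constant, with an open subset mapping into the branch.

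On $\mathcal L_P$ the matrix $Y_1$ is constant, and $Y$ is a constant matrix $Y_0$ times the period matrix. On the open subset, a lift of $u$ to $X$ therefore agrees with the algebraic map $Y_0^{-1}\beta Y_1E$ to the Grassmannian. By analytic continuation, this map sends the whole curve into $X$ and lifts $u$ everywhere. Since $X$ is a bounded domain, the map is constant. So $u$ is constant, a contradiction.
\end{proof}

Apply Theorem~\ref{thm:Bi} at $P=(u_0,Y(u_0),Y(s_1),0)$, where $u_0$ is the centre of $Q$. By Lemma~\ref{lem:cover} we may take $\log R\ll DH$. The choice of $r_i$ and $r$ puts every point \eqref{eq:tag} in $\Phi(\mathcal B\cap V)$. By Lemma~\ref{lem:alg}, $u$ is constant on one geometric component of each $W_\alpha$. The other components are Galois conjugates of this one, so $u$ is constant on each of them too. The number of points $s'$ is thus at most $\sum_\alpha\deg W_\alpha\ll(DH)^C$. This proves Theorem~\ref{thm:count}.

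\section{Heights of Hecke translates: proof of Theorem~\ref{thm:height}}\label{sec:height}

We regard modular forms as logarithmic pluricanonical forms and bound their denominators on a finite \'etale cover. The local input is the following lemma. It is a variant of Lenstra's bound for the different, used by Javanpeykar \cite{Ja} to bound heights of covers of curves. The way we measure pluricanonical forms is in the spirit of \cite{Te}.

\begin{Lem}\label{lem:der}
Let $k$ be a field of characteristic zero with a non-archimedean absolute value of residue characteristic $p>0$. Let $\partial$ be a derivation of $k$ with $|\partial b|\le c|b|$ for all $b\in k$. Let $k'/k$ be a Galois extension of degree $e$, with any extension of the absolute value. Then $|\partial t|\le c\,|e|^{-1}|t|$ for all $t\in k'$.
\end{Lem}

\begin{proof}
We may complete $k$ and extend $\partial$ to an algebraic closure. A finite tame extension is built from two kinds of step. In an unramified step, the generator $\theta$ is a unit whose minimal polynomial $P$ has separable irreducible reduction, and $\partial\theta=-P^\partial(\theta)/P'(\theta)$. In a totally ramified step, $\theta^q$ lies in the base for a prime $q\ne p$. In both cases $|\partial\theta|\le c|\theta|$, and the powers of $\theta$ form an orthogonal basis. The hypothesis therefore holds on the maximal tame extension of $k$, with the same $c$.

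So we may assume that the absolute Galois group of $k$ is a pro-$p$ group. By induction we may also assume that $k'=k(\theta)$ with $\theta^p=b\in k$. Polynomials of degree less than $p$ split over $k$. Hence $k'^\times$ is generated by $k^\times$ and the elements $\theta-\beta$ with $\beta\in k$. Logarithmic derivatives are additive, so after rescaling $\theta$ it is enough to treat $\theta$ and $\theta-1$.

We have $\partial\theta/\theta=\partial b/pb$. This settles $\theta$, and also $\theta-1$ if $|\theta-1|\ge|\theta|$. Otherwise $|\theta|=1$, and
$$
|\partial(\theta-1)|=|p|^{-1}|\partial(b-1)|\le c\,|p|^{-1}|\theta^p-1|\le c\,|p|^{-1}|\theta-1|.\qedhere
$$
\end{proof}

We use some standard facts on compactifications \cite{Mumford,Pink}. The canonical bundle of $S$ extends to an ample bundle $\omega$ on the Baily--Borel compactification $S^*$. Its pullback to a smooth projective toroidal compactification $\overline S$ is the logarithmic canonical bundle. The maps between Shimura varieties of different neat levels extend to finite maps of their Baily--Borel compactifications, compatibly with $\omega$.

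Fix a large $k$ and two families of sections of $\omega^k$ over $F$:
\begin{itemize}
\item $f_0,\dots,f_n$, which define a finite morphism $f\colon S^*\to\mathbb P^n$;
\item $\varphi_0,\dots,\varphi_m$, which vanish on the boundary and define an embedding $\varphi\colon S\to\mathbb P^m$.
\end{itemize}
Put $u_i=f_i/f_0$ and $\vartheta=\dlog u_1\wedge\dots\wedge\dlog u_n$.

Let $s=[x,g]$ and $s'=[x,ga]$ with $\|a\|\le\Delta$. The group $K$ contains the principal congruence subgroup of some fixed level $c$. Let $K'$ be the principal congruence subgroup of level $c\|a\|^2$. It is normal in $K$, it lies in $aKa^{-1}$, and its index $e$ is $\ll\Delta^C$. The Shimura variety of level $K'$ has two finite \'etale maps to $S$ of degree $e$,
$$
\pi_1[x',g']=[x',g'],\qquad\pi_2[x',g']=[x',g'a],
$$
and $\pi_1$ is Galois. Let $S'$ be its $F$-component containing the point $y=[x,g]$. We view $F(S')$ as an extension of $F(u)=F(u_1,\dots,u_n)$ through $\pi_1$.

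Fix $j$ and put $\psi=\pi_2^*\varphi_j/\pi_1^*f_0\in F(S')$. Let
$$
T^{e'}+P_1T^{e'-1}+\dots+P_{e'},\qquad e'\ll e,
$$
be its characteristic polynomial over $F(u)$. The form $\pi_2^*\varphi_j$ is a section of the pullback of $\mathcal O(1)$ under a finite map to $\mathbb P^n$. Hence $P_i$ is a polynomial in $u$ of degree at most $i$. We bound its coefficients at each place $v$ of $F$. Below, $C_v\ge1$ denotes constants that are independent of $a$ and equal to $1$ for almost all $v$.

\subsection{Finite places}

Let $w$ be any extension to $F(S')$ of the Gauss norm of $F(u)$ at $v$. The derivations $u_i\partial/\partial u_i$ do not increase the Gauss norm. Apply Lemma~\ref{lem:der} first to the Galois closure over $F(u)$ of the function field of $\pi_1(S')$, which has fixed degree, and then to $\pi_1$. We obtain
\begin{equation}\label{eq:dlog}
\left|\frac{\dlog t_1\wedge\dots\wedge\dlog t_n}{\vartheta}\right|_w\le C_v|e|_v^{-n}\qquad(t_1,\dots,t_n\in F(S')^\times).
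\end{equation}

Cover $\overline S$ by finitely many open sets on which the logarithmic canonical bundle is generated by a form $\dlog t_{\lambda1}\wedge\dots\wedge\dlog t_{\lambda n}$. On each of them, $\varphi_j$ is a regular function $b_\lambda$ times the $k$-th power of this form. Since $\overline S$ is projective, the Nullstellensatz gives $\min_\lambda|b_\lambda|\le C_v$ for every absolute value that extends $v$ on the function field of a component of $\overline S$. We apply this to the restriction of $w$ through $\pi_2$.

The function $\vartheta^k/f_0$ is fixed and algebraic over $F(u)$, so $|\vartheta^k/f_0|_w\le C_v$. Together with \eqref{eq:dlog}, these bounds give
$$
|\psi|_w\le c_v:=C_v|e|_v^{-kn}
$$
for every $w$. The coefficients of $P_i$ are therefore at most $c_v^i$ at $v$.

\subsection{Infinite places}

Fix a complex embedding $v$ of $F$, and a closed polydisc in $\C^n$ near which $f$ is an unramified covering by points of $S$. On each sheet of $S'$ above this polydisc, $\psi$ is holomorphic.

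The form $\varphi_j$ has poles of order at most $k-1$ on $\overline S$, so the measure $|\varphi_j|^{2/k}$ has finite mass. The integral of $|\psi|^{2/k}$ over a sheet is thus
$$
\ll\int_{S'}|\pi_2^*\varphi_j|^{2/k}\le e\int_S|\varphi_j|^{2/k}\ll e .
$$
By the mean value inequality, $|\psi|\ll e^{k/2}$ above a fixed smaller polydisc. So $|P_i|\le(Ce^{1+k/2})^i$ on that polydisc. As $\deg P_i\le i$, the absolute values of the coefficients of $P_i$ sum to at most $(c_v/2)^i$, where $c_v=C_ve^{1+k/2}$.

\subsection{Summing over all places}

Homogenise the characteristic equation and evaluate it at $y$, using any basis of the fibre of $\omega^k$. The usual bound for the roots of a polynomial gives, at every place above $v$,
$$
\max_j|\pi_2^*\varphi_j(y)|\le c_v\max_i|\pi_1^*f_i(y)| .
$$
By the product formula for $e$, the weighted sum of the $\log c_v$ is $O(\log2e)$. Writing $h_{\mathbb P}$ for the projective Weil height, we get
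$$
h_{\mathbb P}(\varphi(s'))\le h_{\mathbb P}(f(s))+O(\log2e)\ll h(s)+\log\Delta .
$$
A morphism of quasi-projective varieties increases heights at most linearly. Applying this to $\varphi^{-1}$ gives $h(s')\ll1+h_{\mathbb P}(\varphi(s'))$. This proves Theorem~\ref{thm:height}.

\section{Proofs of Corollary~\ref{cor:known} and Theorem~\ref{thm:ZP}}

\begin{proof}[Proof of Corollary~\ref{cor:known}]
(1) Let $s$ be the point defined by $A^2$ on the Shimura variety of $\mathrm{PGSp}_{4g}$. Then $h(s)\ll_gh$ by \cite{Fa}. The lattice $\Lambda(s)$ consists of the skew endomorphisms of $A^2$, and $-B$ is a fixed multiple of the Rosati form. By Theorem~\ref{thm:main}, it has a basis of vectors of length $\ll(dh)^C$. It contains $\left(\begin{smallmatrix}0&f\\-f^\dagger&0\end{smallmatrix}\right)$ for every $f\in\End(A_{\Qb})$. So the upper right entries of the basis vectors generate $\End(A_{\Qb})$.

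Applied to $A\times A'$, this gives small generators of the group of homomorphisms $A\to A'$. The degree is a polynomial of degree $2g$ on that group. If it is not identically zero, it is nonzero at a bounded combination of the generators.

(2) The discriminant of \cite{BSY} is the quantity $Id_L$ formed with $\bM$ in place of $\bT$. If $\bM$ is a torus, it lies in $\bZ$ and commutes with it, so $\bM\subset\bT$. Its splitting field is then contained in $L$, and its index divides $I$. The claim follows from Proposition~\ref{prop:centre}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ZP}]
We follow the Pila--Zannier strategy in the form of \cite{HP}. Enlarge $F$ so that $\mathcal C$ is defined over it. Constants may now depend on $\mathcal C$ and $A$.

Let $s=[x,g]$ be one of the points in question, of degree $d$. Then $\bX_{\Lambda(s)}$ has dimension at most $n-2$ at $x$. In the notation of Proposition~\ref{prop:few}, this dimension is that of the space of tangent vectors at $\tilde s$ fixed by a subgroup of finite index in the stabiliser of $\tilde s$. It is therefore the same for all $d$ conjugates of $s$.

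By Lemma~\ref{lem:cover}, each conjugate has a lift $y\in\mathcal F$ within distance $O(\log2d)$ of $y_0$. By Theorem~\ref{thm:main}, its Hodge classes are spanned by a tuple $\xi\in\fg^N$ of multiplicative height $\ll d^C$. For $\xi\in\fg_\C^N$ put
$$
\check X_\xi=\{y\in\check X:\ \xi_1,\dots,\xi_N\in\mathrm{Fil}^0_y\fg_\C\}.
$$
The $d$ pairs $(\xi,y)$ lie in the set
$$
\mathcal D=\{(\xi,y)\in\fg_\R^N\times\mathcal F:\ [y,g_0]\in\mathcal C,\ \ y\in\check X_\xi,\ \ \dim_y\check X_\xi\le n-2\}.
$$
The local monodromies are unipotent, so the entries of $Y$ are polynomials in the $\log x_i$ with meromorphic coefficients. Hence $\mathcal D$ is definable in $\R_{\mathrm{an},\exp}$.

Suppose that $d$ is large. By \cite[Corollary~7.2]{HP}, there is a continuous definable path in $\mathcal D$ along which $\xi$ is semialgebraic and $y$ is not constant. The values of $\xi$ lie in a complex variety of dimension at most one. The values of $y$ therefore lie in a proper algebraic subvariety of $\check X$. Some irreducible analytic component of the preimage of $\mathcal C$ in $X$ contains uncountably many of these values, so it lies in that subvariety.

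The Zariski closure of this component is stable under the connected algebraic monodromy group of $\mathcal C$. The real orbit of that group uniformises a weakly special subvariety containing $\mathcal C$ \cite{Moonen}, so by hypothesis it is all of $X$. This is a contradiction. Thus $d(s)$ is bounded, hence so is $h(s)$, and Northcott's theorem gives the result.
\end{proof}

\end{document}
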